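\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sol}{\mathrm{Sol}_3}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathit{II}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\dive}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Umbilic points in homogeneous $3$-manifolds]{The Carath\'eodory conjecture and the number of umbilic points in homogeneous $3$-manifolds}
\author{Claude}
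\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the least number of umbilic points of a closed surface of genus $g\geq1$ in every simply-connected homogeneous Riemannian $3$-manifold. If the space has no totally umbilical surfaces, this number is $g-1$ or $\lceil(4g-4)/3\rceil$, and every isolated umbilic has index between $-2$ and $2$. We also decide the Carath\'eodory conjecture in all these spaces, except for a set of non-unimodular groups of dimension at most one. It holds for all smooth spheres in $\Nil$, $\widetilde{\mathrm{Sl}}_2(\R)$ and the Berger spheres, whereas $\Sol$ contains real analytic strictly convex spheres with a single umbilic.
\end{abstract}

\maketitle

\section{Introduction}

A point of a surface in a Riemannian $3$-manifold is called \emph{umbilic} if the two principal curvatures agree there. At an isolated umbilic the principal directions have a half-integer \emph{index}, and on a closed surface with finitely many umbilics the indices add up to the Euler characteristic. The Carath\'eodory conjecture asserts that a convex sphere in $\R^3$ has at least two umbilics, and the Loewner conjecture that no index exceeds $1$. The purpose of this paper is to study these questions, and their analogues in higher genus, in homogeneous $3$-manifolds.

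Given a simply-connected homogeneous $3$-manifold $M$, let $u_g(M)$ be the least number of umbilics of a closed orientable surface of genus $g$ immersed in $M$. We will say that the Carath\'eodory conjecture holds in $M$ if $u_0(M)\geq2$, so no convexity is assumed. Recall that $M$ is either $\s^2(\kappa)\times\R$ or a \emph{metric Lie group}, that is, a Lie group with a left-invariant metric~\cite[Theorem~2.4]{MP}.

The earlier results closest to ours are the following.
\begin{itemize}
\item In $\R^3$, Hamburger~\cite{Ham} proved both conjectures for real analytic surfaces (see also~\cite{Iva}). Smooth counterexamples to both were announced by Alp\"oge~\cite{Alp} in 2026, and further ones were given by Ando and Umehara~\cite{AU}.
\item Guilfoyle~\cite{Gui} constructed special metrics, arbitrarily close to the flat one, in which the conjectures fail. We do not know of any previous example of a metric in which all smooth spheres are shown to have two umbilics.
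\item Totally umbilical surfaces in homogeneous $3$-manifolds were classified by Manzano and Souam~\cite{MS}, after work of Tsukada~\cite{Tsu} and of Souam and Toubiana~\cite{ST}. Most of these spaces contain none, but the classification does not bound the index or the number of isolated umbilics.
\end{itemize}

We will show that the existence of totally umbilical surfaces governs the umbilics of all other surfaces.

\begin{theorem}\label{thm:main}
Every simply-connected homogeneous $3$-manifold $M$ satisfies $u_1(M)=0$ and belongs to exactly one of the following four types.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline Type&Sharp range of the index&$u_0(M)$&$u_g(M)$, $g\geq2$\\\hline\hline
I&$[-3/2,\,3/2]$&$2$&$\lceil(4g-4)/3\rceil$\\
II&$[-2,\,3/2]$&$2$&$g-1$\\
III&$[-2,\,2]$&$1$&$g-1$\\
IV&unbounded&$1$&$1$\\\hline
\end{tabular}
\end{center}
The space is of type IV if and only if it contains a totally umbilical surface. All the minima are attained by embedded surfaces.
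\end{theorem}

The type can be read from the structure constants:
\begin{enumerate}
\item Unimodular groups are completely classified in Theorem~\ref{thm:uni}, and all four types occur. The spaces $\E(\kappa,\tau)$ with $\tau\neq0$ and $\kappa\neq4\tau^2$ are of type~I. Hence the Carath\'eodory conjecture, which is false for smooth spheres in $\R^3$, is true in $\Nil$, $\widetilde{\mathrm{Sl}}_2(\R)$ and the non-round Berger spheres. On the other hand, $\Sol$ and certain homogeneous metrics on $\s^3$, arbitrarily close to the round one, contain real analytic strictly convex spheres with only one umbilic (Corollary~\ref{cor:convex}).
\item Non-unimodular groups are treated in Theorem~\ref{thm:nouni}. Up to homothety they form a $2$-parameter family, and we determine $u_g$ for $g\geq1$ throughout it. On a subset of dimension at most one we are not able to tell type~II from type~III, so $u_0$ remains undecided there.
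\end{enumerate}

The lower bounds come from the Cotton tensor, which limits the order of vanishing of the trace-free second fundamental form. The first equation on the Gauss map found in~\cite{MS} says that the normal is a null vector of this tensor, and our computations refine those of that paper. In particular, we recover its non-existence results. The upper bounds use a rapidly oscillating deformation based on Alp\"oge's idea.

Two by-products concern arbitrary metrics. The Loewner bound fails at every point where the Cotton tensor is non-zero (Corollary~\ref{cor:germs}), and for a generic metric all indices lie in $[-5/2,5/2]$ (Proposition~\ref{prop:generic}).

All surfaces are connected and of class $C^\infty$, and ambient manifolds are oriented.

\section{Preliminaries on metric Lie groups}

The \emph{Cotton tensor} of a Riemannian $3$-manifold is the symmetric trace-free tensor $C$ such that
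\begin{equation}\label{eq:cotton}
C(N,N)=(\overline\nabla_X\Ric)(Y,N)-(\overline\nabla_Y\Ric)(X,N)
\end{equation}
for every positive orthonormal basis $\{X,Y,N\}$. It vanishes identically if and only if the metric is locally conformally flat. We regard $C$ and $\Ric$ also as endomorphisms.

In a metric Lie group $G$ we identify every tangent space with $\R^3$ by means of a left-invariant orthonormal frame $\{E_1,E_2,E_3\}$. There is a matrix $\Lambda$ such that $\overline\nabla_XY=\Lambda X\times Y$ for left-invariant $X,Y$. The formulas below for $\Lambda$ and $\Ric$ can be found in~\cite{Mil,MP} and~\cite[Section~2]{MS}. Those for $C$ follow from them and~\eqref{eq:cotton}. Rescaling the metric and reversing the orientation do not affect umbilics.

\subsection{Unimodular metric Lie groups}
The frame can be chosen so that $[E_i,E_j]=(\mu_i+\mu_j)E_k$ for cyclic $(i,j,k)$, and then $\Lambda=\diag(\mu_1,\mu_2,\mu_3)$. Let $e_1,e_2,e_3$ be the elementary symmetric functions of the $\mu_i$, and let $\Lambda^*=\diag(\mu_2\mu_3,\mu_1\mu_3,\mu_1\mu_2)$ be the adjugate of $\Lambda$. Then
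\begin{equation}\label{eq:C-uni}
\Ric=2\Lambda^*,\qquad C=2e_2(e_1I-\Lambda)-4e_1\Lambda^*.
\end{equation}
Equivalently, $C$ is diagonal with $C_{ii}=2\mu_j^2(\mu_i-\mu_k)+2\mu_k^2(\mu_i-\mu_j)$.

\begin{remark}\label{rmk:examples}
The space $\E(\kappa,\tau)$, $\tau\neq0$, corresponds to $\mu_1=\mu_2=\tau$ and $\mu_3=\frac{\kappa}{2\tau}-\tau$. The standard $\Sol$ corresponds to $(-1,0,1)$. If $e_3=0$ and $e_2<0$, then $G$ contains totally geodesic surfaces~\cite{Tsu,MS}.
\end{remark}

\subsection{Non-unimodular metric Lie groups}
Up to homothety, $G$ is a semidirect product $\R^2\ltimes_{A(a,b)}\R$ depending on two constants $a,b\geq0$, and
\begin{equation}\label{eq:nouni}
\Lambda=\begin{pmatrix}ab&1-a&0\\-1-a&-ab&0\\0&0&b\end{pmatrix},\qquad
\Ric=-2I-2a(1+b^2)\diag(1,-1,a).
\end{equation}
We get $C=-2a(1+b^2)\widehat C$, where
\begin{equation}\label{eq:C-nouni}
\widehat C=\begin{pmatrix}-b(a^2-a+2)&a^2-1&0\\a^2-1&b(a^2+a+2)&0\\0&0&-2ab\end{pmatrix}.
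\end{equation}
If $ab=0$, then $G$ contains totally geodesic surfaces~\cite{MS}.

\section{Umbilic points and the Cotton tensor}

Let $\Sigma$ be a surface in an arbitrary Riemannian $3$-manifold, with unit normal $N$, shape operator $A=-\overline\nabla N$, second fundamental form $\II$ and mean curvature $H$. We write $B=A-HI$ and $\rho=(\Ric\,N)^\top$, where $\top$ denotes the component orthogonal to $N$.

Take a conformal coordinate $z=x+iy$ centered at $p\in\Sigma$, with metric $e^{2\omega}|dz|^2$ and $\omega(0)=0$, and set
\[\Phi=\II(\partial_x,\partial_x)-\II(\partial_y,\partial_y)+2i\,\II(\partial_x,\partial_y).\]
The umbilics are the zeros of $\Phi$, and the index of an isolated one is half the degree of $\Phi$ around it. The \emph{order} of an umbilic is the order of vanishing of $\Phi$. We denote by $\Phi_k$ the term of degree $k$ in the Taylor series of $\Phi$.

For the normal graph of a $C^1$-small function $v$, the trace-free second fundamental form is represented in the coordinate $z$ by
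\begin{equation}\label{eq:graph}
\Phi+4v_{\bar z\bar z}+O\bigl((|v|+|dv|)(1+|D^2v|)\bigr).
\end{equation}

The first lemma is a standard consequence of the Codazzi equation.

\begin{lemma}\label{lem:codazzi}
We have $\dive B=\nabla H-\rho$, and
\begin{equation}\label{eq:basic}
\Imag\Phi_{zz}=-\tfrac12e^{4\omega}C(N,N)+\mathcal L\Phi,
\end{equation}
where $\mathcal L$ is a real-linear first-order operator with smooth coefficients.
\end{lemma}

\begin{proof}
The first identity is the trace of the Codazzi equation. We regard its terms as $1$-forms and apply $d$. On a positive orthonormal tangent basis,
\[d\rho(X,Y)=C(N,N)-\Ric(BX,Y)+\Ric(BY,X).\]
On the other hand, $\dive B=e^{-2\omega}(\Real\Phi_z\,dx+\Imag\Phi_z\,dy)$. Its differential, evaluated at $(X,Y)$, is $2e^{-4\omega}\Imag\Phi_{zz}$ plus first-order terms in $\Phi$.
\end{proof}

By a \emph{jet} we mean a triple $(p,N,\lambda)$, where $N$ is a unit vector at $p$ and $\lambda\in\R$. The jet of an umbilic is $(p,N(p),H(p))$. At an umbilic, the differential of the function $c=C(N,N)$ on $\Sigma$ is
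\[\ell(X)=(\overline\nabla_XC)(N,N)-2\lambda C(X,N),\qquad X\perp N.\]
A jet will be called \emph{null} if $C(N,N)=0$, and \emph{critical} if also $\ell=0$.

At an umbilic of order at least $2$ we have $dc=\ell+O(|z|^2)$, with $\ell$ evaluated at $(N,H)$, as well as $\overline\nabla N=-\lambda I$ and $\nabla H=\rho$ at $p$. Hence, if the jet is critical, the Hessian of $c$ at $p$ depends only on the jet. We denote it by $q$. Finally, we define polynomials on $N^\perp$ by
\[c_{-1}=0,\qquad c_0=C(N,N),\qquad c_1(w)=\ell(w),\qquad c_2(w)=\tfrac12q(w,w).\]

\begin{lemma}\label{lem:jets}
An umbilic of order at least $3$ has a null jet, one of order at least $4$ has a critical jet, and one of order at least $5$ has $q=0$.

Conversely, let $1\leq k\leq4$ and take a jet, which is null if $k=3$ and critical if $k=4$. A complex homogeneous polynomial $\Psi$ of degree $k$ satisfies $\Phi=\Psi+O(|z|^{k+1})$ for some surface with this jet if and only if
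\begin{equation}\label{eq:leading}
\Imag\Psi_{zz}=-\tfrac12c_{k-2}.
\end{equation}
\end{lemma}

\begin{proof}
The first statement and the necessity of~\eqref{eq:leading} follow by comparing lowest-order terms in~\eqref{eq:basic}.

For $j\geq1$, the map $\Psi\mapsto\Imag\Psi_{zz}$ takes complex homogeneous polynomials of degree $j$ onto real ones of degree $j-2$, so its kernel has real dimension $j+3$. The map $v\mapsto4v_{\bar z\bar z}$ is injective on real homogeneous polynomials of degree $j+2$ and takes values in that kernel, so it is onto the kernel. By~\eqref{eq:graph}, we can thus add any element of the kernel to $\Phi_j$ without changing the lower terms or the jet. Starting with any surface with the given jet, we remove $\Phi_1,\dots,\Phi_{k-1}$ successively and then make $\Phi_k=\Psi$.
\end{proof}

An umbilic of finite order $k$ will be called \emph{regular} if $\Phi_k$ vanishes only at the origin. It is then isolated, and its index is computed from $\Phi_k$.

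\begin{corollary}\label{cor:germs}
At a point $p$ there are regular umbilics, of order at most $4$, with the following indices:
\begin{itemize}
\item[a)] $1$, $-1/2$, $-1$ and $-3/2$, in all cases;
\item[b)] $3/2$, if $C\neq0$ at $p$;
\item[c)] $-2$, if there is a critical jet at $p$;
\item[d)] $2$, if there is a critical jet at $p$ with $\det q<0$.
\end{itemize}
\end{corollary}

\begin{proof}
Null jets exist because $C$ is trace-free. Adding a large multiple of $\bar z^k$ to a solution of~\eqref{eq:leading} gives index $-k/2$, and a non-zero solution of the form $\alpha z^2$ gives index $1$. This proves a) and c).

If $C\neq0$, choose $N$ with $C(N,N)=0$ and $CN\neq0$, and then $\lambda$ with $\ell\neq0$. Equation~\eqref{eq:leading} has a solution $\alpha z^3$ with $\alpha\neq0$, which proves b).

If $\det q<0$, write $-\frac12c_2=24\,l_1l_2$ for a positively oriented pair of real linear forms. Then $l_1+il_2=\alpha z+\beta\bar z$ with $|\alpha|>|\beta|$, and $\Psi=\alpha^{-2}(l_1+il_2)^4$ solves~\eqref{eq:leading} and has degree $4$ around the origin.
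\end{proof}

We now turn to upper bounds, for which regularity cannot be assumed.

\begin{lemma}\label{lem:index}
Let $p$ be an isolated umbilic of finite order $k$.
\begin{itemize}
\item[a)] Its index lies in $[-k/2,k/2]$.
\item[b)] If $k=4$, the index is $2$ and $q\neq0$, then either $\det q<0$, or $q$ has rank one and the cubic Taylor term of $c$ vanishes on $\ker q$.
\end{itemize}
\end{lemma}

\begin{proof}
Take positively oriented linear coordinates $(\xi,y)$ with $\Phi_k(0,1)\neq0$. The Malgrange preparation theorem for complex-valued functions~\cite[Theorem~7.5.5]{Hor} gives
\[\Phi=E(\xi,y)\bigl(y^k+a_1(\xi)y^{k-1}+\dots+a_k(\xi)\bigr),\]
with smooth $E$ and $a_j$, and $E(0,0)\neq0$. As the order is $k$, we have $a_j=O(\xi^j)$. So the second factor is $\xi^kP(\xi,y/\xi)$, where $P(\xi,\eta)$ is monic in $\eta$ with smooth coefficients.

For small $\xi\neq0$, the polynomial $P(\xi,\cdot)$ has no real roots. Let $n_\pm$ be the number of its roots in the upper half-plane for $\pm\xi>0$. Consider a small rectangle which is thin in the $\xi$-direction. Along each long side, a root contributes almost $\pi$ or $-\pi$ to the variation of the argument, according to its half-plane. The short sides contribute almost nothing. Hence $\deg\Phi=n_++n_--k$, and a) follows.

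In the situation of b), all roots lie in the upper half-plane for $\xi\neq0$. Letting $\xi\to0$, we see that $\Phi_4$ is a product of four factors $\alpha_jz+\beta_j\bar z$ with $|\alpha_j|\geq|\beta_j|$. Thus $\Phi_4=\bar z^4f(z/\bar z)$, where $f$ is a quartic with roots in the closed unit disk, and $(\Phi_4)_{zz}=\bar z^2f''(z/\bar z)$. By the Gauss--Lucas theorem, the roots of $f''$ lie in the closed disk. If both are interior, then $(\Phi_4)_{zz}$ has degree $2$, so $q$ is indefinite by~\eqref{eq:leading}.

Assume that $q$ is not indefinite. Then $f''$ has a root on the unit circle, and the same theorem shows that it is a root of $f$ of multiplicity $n\in\{3,4\}$. After rotating $z$, we get that $y^n$ divides $\Phi_4$. Hence $y$ divides $q$, and $q$ is a multiple of $y^2$.

We apply the preparation above with $\xi=x+ty$ for a suitable $t\in\R$. If $n=3$, we split off the simple root of $P$ by the implicit function theorem. In both cases we obtain a factor $\eta^n+b_1(\xi)\eta^{n-1}+\dots+b_n(\xi)$ of $P$, with smooth $b_j$ vanishing at $0$, whose roots $\eta_j$ satisfy $\Imag\eta_j\geq0$.

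Since $\sum\eta_j=-b_1$, we have $\Imag\eta_j=O(\xi)$. Moreover $b_1'(0)$ is real, because $\Imag b_1\leq0$. The smooth function $\Real\sum\eta_j^2$ vanishes at $0$ and is bounded below by $-O(\xi^2)$, so it is $O(\xi^2)$. Therefore $\eta_j=O(\xi)$ and $b_j=O(\xi^j)$.

Give weight $1$ to $x$ and weight $2$ to $y$. We have shown that the Taylor series of $\Phi$ has the form
\[\alpha x\bigl(y^3+b_1'(0)x^2y^2+s_2x^4y+s_3x^6\bigr)+(\text{terms of weight}\geq8),\]
with $\alpha=0$ if $n=4$. Modulo terms of weight at least $4$,
\[\Phi_{zz}\equiv-\tfrac14\Phi_{yy}\equiv-\tfrac12\alpha\bigl(3xy+b_1'(0)x^3\bigr),\qquad\mathcal L\Phi\equiv0.\]
As $q$ has no term in $xy$, the number $\alpha$ is real. By~\eqref{eq:basic}, $c$ has no term in $x^3$.
\end{proof}

Before specializing to Lie groups, we record what happens for a generic metric. The argument is a dimension count, in the spirit of the results of~\cite{MW,LP} on totally geodesic submanifolds.

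\begin{proposition}\label{prop:generic}
For a residual set of smooth metrics on a $3$-manifold, every umbilic of every surface has order at most $5$. Consequently, a closed orientable surface of genus $g$ has at least $(4g-4)/5$ umbilics.
\end{proposition}

\begin{proof}
The $5$-jet of $B$ at a point has $42$ components. It depends on the $6$-jet of the metric and on the $7$-jet of the surface, and $7$-jets of surfaces through a given point form a manifold of dimension $35$. If the surface is $\{x_3=0\}$, adding $x_3h$ to the metric, with $h$ a tangential symmetric tensor, changes $\II$ by a non-zero multiple of $h$. So the $42$ equations are independent. The $6$-jets of metrics admitting an umbilic of order at least $6$ thus form a semialgebraic set of codimension at least $7$, which a generic metric avoids by Thom's transversality theorem. The last assertion follows from Lemma~\ref{lem:index} and the Poincar\'e--Hopf theorem.
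\end{proof}

In a metric Lie group, $N$ becomes the left-invariant Gauss map, and
\[dN=K-A,\qquad\text{where }KX=N\times\Lambda X.\]
Let $\Gamma=\{N\in\s^2:C(N,N)=0\}$. Near a point of $\Gamma$ where $CN\neq0$, we define the following functions of $N\in\s^2$:
\[h=2|(CN)^\top|,\quad Y=\tfrac2h(CN)^\top,\quad Z=N\times Y,\quad m=\langle\Lambda Z,Z\rangle,\quad V=N\times\rho.\]
There $\Gamma$ is a regular curve with unit tangent $Z$. A prime will denote the derivative along $\Gamma$ in the direction of $Z$.

\begin{lemma}\label{lem:group}
Let $N\in\Gamma$ with $CN\neq0$. There is a critical jet with normal $N$ if and only if $m(N)=0$, and then $\lambda$ is unique. This jet has the following properties.
\begin{itemize}
\item[a)] If $m'\neq0$ and $\rho\neq0$, then $q\neq0$.
\item[b)] If $\langle\Lambda V,V\rangle\neq0$, then $q\neq0$, $\langle\rho,Z\rangle\neq0$ and
\begin{equation}\label{eq:detq}
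\det q=-h^2m'\,\frac{\langle\Lambda V,V\rangle}{\langle\rho,Z\rangle}.
\end{equation}
\item[c)] If $\langle\Lambda V,V\rangle\neq0$, $m'=0$ and $m''\neq0$, then no isolated umbilic with this jet has index $2$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\lambda_0=\langle KY,Y\rangle$ and note that $\langle KZ,Y\rangle=-m$. Since $dc=h\langle Y,dN\rangle$, on any surface we have
\begin{equation}\label{eq:dc}
dc(Y)=h(\lambda_0-H)+O(|B|),\qquad dc(Z)=-hm+O(|B|).
\end{equation}
So the jet is critical exactly when $m=0$ and $\lambda=\lambda_0$. In that case, take a surface with this jet and an umbilic of order at least $4$. At $p$ we have $dN(X)=\theta(X)Z$ for some linear form $\theta$. Differentiating~\eqref{eq:dc} gives
\begin{equation}\label{eq:q}
q(X,Y)=h\bigl(\lambda_0'\theta(X)-\langle\rho,X\rangle\bigr),\qquad q(X,Z)=-hm'\theta(X).
\end{equation}
Item a) follows at once.

Since $V=\langle\rho,Y\rangle Z-\langle\rho,Z\rangle Y$, equation~\eqref{eq:q} gives $\det q=h^2m'\theta(V)$. Moreover,
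\[\theta(V)\langle\rho,Z\rangle=\langle(K-\lambda)V,\rho\rangle=-\langle\Lambda V,V\rangle.\]
If $q=0$, then $\rho$ is dual to $\lambda_0'\theta$, so $\lambda_0'\theta(V)=0$ and the left-hand side vanishes. This proves b).

In case c), $\ker q$ is spanned by $Z$. From $q(Z,Y)=0$ and $\langle\rho,Z\rangle\neq0$ we get $\theta(Z)\neq0$. Along the integral curve of $Z$ in $\Sigma$ starting at $p$ we have $c=O(t^3)$, so the Gauss map stays within $O(t^3)$ of $\Gamma$, and its initial velocity is $\theta(Z)Z$. By~\eqref{eq:dc},
\[\frac{dc}{dt}=-\tfrac12hm''\theta(Z)^2t^2+O(t^3).\]
Thus the cubic term of $c$ does not vanish on $\ker q$. An umbilic of index $2$ with this jet would have order exactly $4$, by Lemmas~\ref{lem:jets} and~\ref{lem:index}, and this contradicts Lemma~\ref{lem:index}\,b).
\end{proof}

\section{Closed surfaces with few umbilic points}

The use of a doubly periodic function with nowhere vanishing trace-free Hessian is due to Alp\"oge~\cite{Alp}. The following function is, as far as we know, essentially his. Let
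\[f(x,y)=\tfrac14(\cos2x-\cos2y)-\tfrac1{32}(\cos4x-\cos4y)+\sin x\sin y.\]
Then
\[\Xi:=4f_{\bar z\bar z}=(\cos2x-\tfrac12)^2+(\cos2y-\tfrac12)^2-\tfrac32+2i\cos x\cos y.\]
Where $\Imag\Xi=0$ we have $\Real\Xi\geq\frac34$. By periodicity, $\Xi$ takes values in a compact subset of $\mathbb C\setminus(-\infty,0]$.

\begin{lemma}\label{lem:cancel}
Let $\Sigma$ be a closed orientable embedded surface, and let $p_1,\dots,p_n$ be isolated umbilics whose indices add up to $\chi(\Sigma)$. Then $\Sigma$ can be deformed away from the $p_i$ into an embedded surface with no other umbilics. If $n\geq1$, the principal curvatures change by at most a universal constant times $\max|B|$.
\end{lemma}

\begin{proof}
By~\eqref{eq:graph} and Sard's theorem, an arbitrarily $C^2$-small deformation away from the $p_i$ makes the number of umbilics finite. Take a closed disk $D\subset\Sigma\setminus\{p_1,\dots,p_n\}$ containing all the other umbilics in its interior, and a conformal coordinate $z$ on $D$.

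By the Poincar\'e--Hopf theorem, $\Phi$ has degree zero along $\partial D$. Hence $\arg\Phi$ extends from $\partial D$ to a harmonic function $\vartheta$ on $D$. Choose $\zeta$ holomorphic in the interior of $D$ with $\zeta'\neq0$ and $\arg\zeta'=-\vartheta/2$.

Let $\delta\in(0,\pi/2)$ be such that $|\arg\Xi|\leq\pi-2\delta$. Take a collar of $\partial D$ on which $\Phi\neq0$ and $|\arg(e^{-i\vartheta}\Phi)|\leq\delta$. Let $\varphi$ be a cutoff function, with values in $[0,1]$, which is supported in the interior of $D$ and equals $1$ off the collar. We consider the normal graph of
\[v=\varepsilon^2L\,\varphi\,e^{2\omega}|\zeta'|^{-2}f(\zeta/\varepsilon),\qquad L=\frac{2\max_D(e^{-2\omega}|\Phi|)}{\min|\Xi|}.\]
By~\eqref{eq:graph}, this replaces $\Phi$ by
\[\Phi+L\varphi e^{2\omega}e^{i\vartheta}\,\Xi(\zeta/\varepsilon)+O(\varepsilon).\]
On the collar, the sum of the first two terms has modulus at least $|\Phi|\sin\delta$. Off the collar, the second term has modulus at least twice that of the first and is bounded away from zero. So the graph has no umbilics over $D$ for small $\varepsilon$, and it is embedded because $v\to0$ in $C^1$. Finally, the Hessian of $v$ is bounded by $L\max|D^2f|+O(\varepsilon)$.
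\end{proof}

We can now give the definition of the four types. A homogeneous $3$-manifold is of
\begin{itemize}
\item \emph{type I} if it has no critical jets;
\item \emph{type II} if it has critical jets, all with $q\neq0$, and no isolated umbilic has index $2$;
\item \emph{type III} if it has critical jets, all with $q\neq0$, and some isolated umbilic has index $2$;
\item \emph{type IV} if it contains a totally umbilical surface.
\end{itemize}
These cases exclude each other by Lemma~\ref{lem:jets}.

\begin{proposition}\label{prop:table}
A simply-connected homogeneous $3$-manifold of one of these types has the properties listed for that type in Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
Let $k=3$ in type I, and $k=4$ in types II and III. By Lemmas~\ref{lem:jets} and~\ref{lem:index}, all indices lie in $[-k/2,k/2]$. The stated ranges are sharp by Corollary~\ref{cor:germs}. Here $C\neq0$, since conformally flat spaces are of type IV. The Poincar\'e--Hopf theorem gives $u_g\geq(4g-4)/k$ for $g\geq2$, and $u_0\geq2$ when index $2$ does not occur. In every type it gives $u_g\geq1$ for $g\neq1$.

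In type IV we take normal graphs over a totally umbilical surface and use~\eqref{eq:graph} with $\Phi=0$. The function $\Real z^{j+2}$ gives index $-j/2$ for every $j\geq1$. As in~\cite{Alp}, the smooth function $v=\exp(-|z|^{-1/2})f(1/z)$ gives
\[\exp(-|z|^{-1/2})\,\bar z^{-4}\bigl(\Xi(1/z)+O(|z|^{1/2})\bigr),\]
so the origin is an isolated umbilic of index $2$.

In each case we therefore have the number of germs stated in the table, with indices adding up to $2-2g$. For $g=1$ no germs are needed. By homogeneity we place them at distinct points of a coordinate ball. An ambient isotopy carries an embedded surface of genus $g$ in this ball onto one that contains the germs, and Lemma~\ref{lem:cancel} removes all other umbilics.
\end{proof}

\begin{remark}\label{rmk:analytic}
If the germs are regular of order at most $4$, the surface can be taken real analytic. Indeed, approximate the embedding in $C^7$ by an analytic one with the same $6$-jets at the $p_i$. Near $p_i$ this changes $\Phi$ by $O(|z|^5)$ with a small constant, and it creates no umbilics elsewhere.
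\end{remark}

\section{Umbilic points in the unimodular case}

Let $G$ be a unimodular metric Lie group with $C\neq0$. We first consider normals in the kernel of $C$.

\begin{lemma}\label{lem:kernel}
If $CN=0$, then the jet $(p,N,\lambda)$ is critical for every $\lambda$, and $\det q<0$ for large $\lambda$. If $q=0$ for some $\lambda$, then $G$ is homothetic to $\Sol$.
\end{lemma}

\begin{proof}
As $C$ is diagonal, trace-free and non-zero, we may assume $N=E_3$. Then $C$ is a non-zero multiple of $\diag(1,-1)$ on $N^\perp$. We have $dc=0$ and $q=2C(dN\cdot,dN\cdot)$, where
\[dN(E_1)=-\lambda E_1+\mu_1E_2,\qquad dN(E_2)=-\mu_2E_1-\lambda E_2.\]
For large $\lambda$ this map is invertible, so $q$ is indefinite. If $q=0$, its image lies in one of the lines $\R(E_1\pm E_2)$, which forces $\mu_2=-\mu_1$. Then $0=C_{33}=4\mu_1^2\mu_3$. Since $\mu_1=\mu_2=0$ would give $C=0$, we get $\mu_3=0$.
\end{proof}

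When $e_2\neq0$ we introduce the scale-invariant constants
\[\alpha=-\frac{2e_1^2}{e_2},\qquad\beta=-\frac{8e_1^3e_3}{e_2^3},\]
and for $\alpha>0$ we put
\[\beta_*=\tfrac15\bigl(7\alpha+2-2\sqrt{\alpha^2+7\alpha+1}\bigr).\]
The condition $\alpha>0$ will be understood to include $e_2\neq0$.

\begin{lemma}\label{lem:uni}
Suppose that $G$ is not of type IV. Critical jets with $CN\neq0$ exist if and only if $\alpha>0$ and $0<\beta\leq\beta_*$, and all of them have $q\neq0$. If $\beta<\beta_*$, one of them has $\det q<0$. If $\beta=\beta_*$, none of them carries an isolated umbilic of index $2$.
\end{lemma}

\begin{proof}
Given $N\in\s^2$, let $U=(\Lambda N)^\top$ and $W=(\Lambda^*N)^\top$. Let $S$ be the adjugate of the compression of $\Lambda$ to $N^\perp$, and write $t=\operatorname{tr}S$ and $v=\det S$. Writing $\Lambda$ in blocks and using the Cayley--Hamilton theorem, we get
\begin{equation}\label{eq:blocks}
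\begin{gathered}
\langle\Lambda N,N\rangle=e_1-t,\quad\langle\Lambda^*N,N\rangle=v,\quad SU=-W,\quad SW=tW+vU,\\
|U|^2=v+(e_1-t)t-e_2,\qquad\langle U,W\rangle=e_3-(e_1-t)v,\\
|W|^2=-t\langle U,W\rangle-v|U|^2.
\end{gathered}
\end{equation}
Also $\langle\Lambda(N\times X),N\times X\rangle=\langle SX,X\rangle$ for $X\perp N$. By~\eqref{eq:C-uni}, $\rho=2W$, the curve $\Gamma$ is given by $e_2t=2e_1v$, and $Y$ is parallel to $e_2U+2e_1W$.

If $e_2=0$, then $e_1\neq0$, so $v=0$ on $\Gamma$ and $Y$ is parallel to $W\neq0$. Then $m=t$, which is non-zero by the last equation in~\eqref{eq:blocks}. If $e_1=0$, then $e_2<0$ and $t=0$ on $\Gamma$, and $m|U|^2=-e_3$. This is non-zero by Remark~\ref{rmk:examples}. In both cases there are no critical jets with $CN\neq0$.

Otherwise we multiply $\Lambda$ by a non-zero constant so that $e_2=2e_1$. Then $e_1=-\alpha$ and $e_3=-\beta$. On $\Gamma$ we have $v=t$, and $Y$ is parallel to $U+W$. Put $s=-t$ and $D=s^2+3s+1$. Then~\eqref{eq:blocks} gives
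\begin{equation}\label{eq:gram}
\begin{gathered}
|U|^2=\alpha(s+2)-s(s+1),\qquad\langle U,W\rangle=s^2-\alpha s-\beta,\\
|W|^2=s\bigl(\langle U,W\rangle+|U|^2\bigr),
\end{gathered}
\end{equation}
and
\begin{equation}\label{eq:m-uni}
m\,|U+W|^2=-D\langle U,W\rangle-s(s+2)|U|^2=\beta D-\alpha s(s+3)+s^2.
\end{equation}
When this expression vanishes, we can eliminate $\langle U,W\rangle$ and obtain
\begin{equation}\label{eq:three}
\begin{gathered}
D\,|U+W|^2=|U|^2,\qquad D^2\bigl(|U|^2|W|^2-\langle U,W\rangle^2\bigr)=s|U|^4,\\
D\,\langle\Lambda V,V\rangle=4D\langle SW,W\rangle=4s^2|U|^2.
\end{gathered}
\end{equation}

At a critical jet with $CN\neq0$ we have $U\neq0$, because $W=-SU$. Hence $s\geq0$, and $\alpha>0$ by~\eqref{eq:gram}. The value $s=0$ would give $e_3=0$ and $e_2<0$, which is excluded. Therefore
\begin{equation}\label{eq:conditions}
s>0,\qquad\alpha(s+2)>s(s+1),\qquad\beta=R(s):=\frac{\alpha s(s+3)-s^2}{s^2+3s+1}.
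\end{equation}

Conversely, assume~\eqref{eq:conditions}. By~\eqref{eq:three}, the numbers in~\eqref{eq:gram} form the Gram matrix of a basis $\{U,W\}$ of a Euclidean plane. The equations $SU=-W$ and $SW=-s(U+W)$ define a symmetric operator with trace and determinant $-s$. The symmetric $3\times3$ matrix whose blocks are the adjugate of $S$, the vector $U$ and the number $e_1+s$ has invariants $e_1,e_2,e_3$. So it is orthogonally conjugate to $\Lambda$. This produces $N\in\Gamma$ with $CN\neq0$, $m=0$ and the given value of $s$.

Now
\[D^2\,\frac{dR}{ds}=\alpha(2s+3)-s(3s+2).\]
Hence $R$ increases from $R(0)=0$ up to a non-degenerate maximum at some $s_*>0$, and then decreases. The maximum value is less than $\alpha$ and makes the discriminant of~\eqref{eq:m-uni} vanish, so it is the smaller root $\beta_*$ of $5\beta^2-(14\alpha+4)\beta+9\alpha^2$. The two inequalities in~\eqref{eq:conditions} imply $R(s)>0$. They hold on $(0,s_*]$, since $(s+2)(3s+2)>(s+1)(2s+3)$. This proves the existence statement.

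By~\eqref{eq:three}, $\langle\Lambda V,V\rangle>0$ at all these jets, so Lemma~\ref{lem:group}\,b) applies. We have $\langle\rho,Z\rangle=v'=-s'$, so $s$ is a local parameter on $\Gamma$. By~\eqref{eq:m-uni}, $m$ is a positive multiple of $\beta-R(s)$. Thus~\eqref{eq:detq} shows that $\det q$ has the sign of $-dR/ds$. If $\beta<\beta_*$, the solution in $(0,s_*)$ has $\det q<0$. If $\beta=\beta_*$, the only solution is $s_*$, and Lemma~\ref{lem:group}\,c) applies.
\end{proof}

\begin{theorem}[The unimodular case]\label{thm:uni}
The type of a unimodular metric Lie group $G$ is given by the first of the following items that applies.
\begin{enumerate}
\item If $C=0$, or if $e_3=0$ and $e_2<0$, then $G$ is of type IV.
\item If $\det C=0$, or if $\alpha>0$ and $0<\beta<\beta_*$, then $G$ is of type III, and it contains an embedded real analytic sphere with exactly one umbilic.
\item If $\alpha>0$ and $\beta=\beta_*$, then $G$ is of type II.
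\item Otherwise, $G$ is of type I.
\end{enumerate}
\end{theorem}

\begin{proof}
Item (1) follows from conformal flatness and Remark~\ref{rmk:examples}. The conditions in (1) are the only cases of type IV used in the proofs of Lemmas~\ref{lem:kernel} and~\ref{lem:uni}, so both lemmas describe the critical jets in all the remaining cases. These jets have $q\neq0$, and the types follow from Corollary~\ref{cor:germs}\,d). The analytic sphere is given by Lemma~\ref{lem:cancel} and Remark~\ref{rmk:analytic}.
\end{proof}

\begin{remark}
In $\E(\kappa,\tau)$ with $\tau\neq0$ and $\kappa\neq4\tau^2$, we have $C=\tau(\kappa-4\tau^2)\diag(-1,-1,2)$, so $\det C\neq0$, and item (1) does not apply. Since $\mu_1=\mu_2$, the vectors $U$ and $W$ are always linearly dependent, which is incompatible with~\eqref{eq:three} for $s>0$. So these spaces are of type I.
\end{remark}

\begin{corollary}\label{cor:convex}
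If $C\neq0$ and $\det C=0$, then $G$ contains arbitrarily small embedded real analytic spheres with positive definite second fundamental form and exactly one umbilic. This applies to $\Sol$, and to the metrics on $\s^3$ given by
\[0<\mu_1<\mu_2,\qquad\mu_3=\frac{\mu_1\mu_2(\mu_1+\mu_2)}{\mu_1^2+\mu_2^2}.\]
\end{corollary}

\begin{proof}
Take $N\in\ker C$ and $\lambda$ large. By Lemma~\ref{lem:kernel} and Corollary~\ref{cor:germs}, there is a germ with jet $(p,N,\lambda)$ and a regular umbilic of index $2$. The geodesic sphere of radius $1/\lambda$ through $p$ with inner normal $N$ has $A=\lambda I+O(1/\lambda)$. The germ is the normal graph over this sphere of a function $v$ with $v(p)=0$, $dv(p)=0$ and $D^2v(p)=O(1/\lambda)$. Cutting off $v$ at a sufficiently small scale, we get a sphere which contains the germ and still has $A=\lambda I+O(1/\lambda)$. Lemma~\ref{lem:cancel} and Remark~\ref{rmk:analytic} preserve this estimate.
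\end{proof}

\section{The non-unimodular case}

Let $G$ be the group with parameters $a,b>0$. By~\eqref{eq:C-nouni}, $\det C\neq0$, so Lemma~\ref{lem:group} describes all critical jets. We introduce the constants
\[\gamma=-b(a^2+2)+i(a^2-1),\qquad d=a^2(1+b^2)+2b^2-1,\qquad\sigma=\frac{9a^2b^2}{|\gamma|^2}.\]
Observe that $\sigma\leq9/8$, $(b+i)\gamma=-d-3ib$, and $(1-\sigma)|\gamma|^2=(a^2-1)(d-6b^2)$. For $s\in\R$ we define
\begin{gather*}
T(s)=\frac{\sqrt{|\gamma|^2+(|\gamma|^2-a^2b^2)s^2}-ab}{|\gamma|^2-a^2b^2},\\
F(s)=2b^2s^2-3b(1-\sigma)s+d(1+\sigma)+abd(5-\sigma)T(s).
\end{gather*}

\begin{lemma}\label{lem:F}
The function $m$ is positive at the points of $\Gamma$ orthogonal to $E_3$. The rest of $\Gamma$ consists of four arcs, each parametrized by $s\in\R$, on which $m$ is a positive multiple of $F(s)$. Moreover:
\begin{itemize}
\item[a)] If $a\geq1$, then $F>0$.
\item[b)] If $d\geq0$, then $F''>0$.
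\item[c)] If $d<0$, then $F$ has exactly two zeros, and both are simple.
\end{itemize}
\end{lemma}

\begin{proof}
Write $N=(\nu_1,\nu_2,\nu_3)$ and $n=\nu_1+i\nu_2$, which is non-zero on $\Gamma$. Put $w=\gamma\bar n/n$ and $ab+w=\xi+i\eta$. In this notation $\widehat CN=((\xi+i\eta)n,-2ab\nu_3)$, so $\Gamma$ is given by $\xi|n|^2=2ab\nu_3^2$. The vector $Z$ is parallel to
\[N\times(\widehat CN+2abN)=\bigl(i\nu_3(3ab+w)n,\ \eta|n|^2\bigr).\]
By~\eqref{eq:nouni}, $\langle\Lambda X,X\rangle=a\Real\bigl((b+i)(X_1+iX_2)^2\bigr)+bX_3^2$. Using $n^2=|n|^2\gamma\bar w/|\gamma|^2$, we find that $m$ is a positive multiple of
\begin{multline*}
2b^2\eta^2+\xi\Real\bigl((d+3ib)(\sigma\bar w+6ab+w)\bigr)\\
=2b^2\eta^2-3b(1-\sigma)\xi\eta+d(1+\sigma)\xi^2+abd(5-\sigma)\xi.
\end{multline*}
The point $(\xi,\eta)$ lies on the circle $(\xi-ab)^2+\eta^2=|\gamma|^2$, which surrounds the origin. If $\nu_3=0$, then $\xi=0$ and $\eta\neq0$, so $m>0$. The arc $\xi>0$ is parametrized by $s=\eta/\xi$, with $1/\xi=T(s)$, and there the expression above equals $\xi^2F(s)$. Each $s$ corresponds to the four normals $(\pm n,\pm\nu_3)$.

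If $a\geq1$, then $d\geq3b^2$ and $|\gamma|\geq a^2-1$, so $|1-\sigma||\gamma|\leq|d-6b^2|\leq d$. As $|s|\leq|\gamma|T(s)$, we get
\[3b|1-\sigma||s|\leq3bd\,T(s)<abd(5-\sigma)T(s),\]
which proves a). Item b) holds because $T$ is convex.

Finally, $sT'-T<ab/(|\gamma|^2-a^2b^2)$. For $d<0$ this gives
\[sF'-F>|d|\Bigl(1+\sigma-\frac{(5-\sigma)\sigma}{9-\sigma}\Bigr)=|d|\,\frac{9+3\sigma}{9-\sigma}>0.\]
Since $F(0)<0$ and $F\to+\infty$ as $|s|\to\infty$, item c) follows.
\end{proof}

\begin{lemma}\label{lem:Q}
Suppose that $a<1$ and
\begin{equation}\label{eq:region}
8b^2(2+a)\geq(1-a)^2(1+a).
\end{equation}
Then $\langle\Lambda V,V\rangle>0$ on $\Gamma$. Inequality~\eqref{eq:region} holds strictly if $a<1$ and $d\geq0$.
\end{lemma}

\begin{proof}
Put $r=(1+a)\nu_2^2-(1-a)\nu_1^2-2a$. The equation of $\Gamma$ can be written as
\begin{equation}\label{eq:conic}
2(1-a^2)\nu_1\nu_2=b\bigl(2a(1+a)+(2+a)r+2a(1-a)\nu_1^2\bigr).
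\end{equation}
By~\eqref{eq:nouni},
\[V=-2a(1+b^2)\bigl((1+a)\nu_2\nu_3,\ (1-a)\nu_1\nu_3,\ -2\nu_1\nu_2\bigr).\]
Using~\eqref{eq:conic}, we obtain an expression that also appears in~\cite[Section~4]{MS}:
\[\langle\Lambda V,V\rangle=4a^2(1+b^2)^2\,b\,\bigl(4\nu_1^2\nu_2^2-ar\nu_3^2\bigr).\]
This is positive if $r<0$, since $E_1,E_2\notin\Gamma$. If $r\geq0$, then $\nu_1\nu_2>0$ by~\eqref{eq:conic}, so $\nu_3^2<1$. The inequality of arithmetic and geometric means then gives
\[4\nu_1^2\nu_2^2\geq\frac{8ab^2(1+a)(2+a)\,r}{(1-a^2)^2}\geq ar,\]
and positivity follows again. Lastly, $d\geq0$ means $b^2(2+a^2)\geq1-a^2$, which implies the strict form of~\eqref{eq:region}.
\end{proof}

\begin{theorem}[The non-unimodular case]\label{thm:nouni}
Let $G$ be the non-unimodular metric Lie group with parameters $a,b\geq0$. If $ab=0$, then $G$ is of type IV. If $ab\neq0$, then $G$ is of type I when $F$ has no zeros, in particular when $a\geq1$, and it is of type II or III when $F$ has a zero. More precisely:
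\begin{enumerate}
\item If $F$ has a double zero, then $G$ is of type II.
\item If $F$ has two simple zeros and~\eqref{eq:region} holds, then $G$ is of type III.
\item If $a<1$ and~\eqref{eq:region} fails, then $F$ has two simple zeros. The group is of type III if $\det q<0$ at one of them, and of type II if $\det q>0$ at both. The pairs $(a,b)$ with $\det q=0$ at one of them lie in a semialgebraic set of dimension at most one.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertions, up to type I, follow from Section~2 and Lemmas~\ref{lem:group} and~\ref{lem:F}. Suppose that $F$ has a zero, so that $a<1$. The eigenvalues of $\Ric$ are then distinct, and no $E_i$ lies on $\Gamma$, so $\rho\neq0$ on $\Gamma$. At a simple zero, Lemma~\ref{lem:group}\,a) gives $q\neq0$.

A multiple zero requires $d\geq0$. It is then the only zero, and it is exactly double. By Lemma~\ref{lem:Q} and items b) and c) of Lemma~\ref{lem:group}, $q\neq0$ and there are no umbilics of index $2$. Hence $G$ is always of type II or III, and (1) holds.

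In case (2), consider the segment of one of the four arcs which joins the two zeros. There $m\leq0$. If $\langle\rho,Z\rangle$ vanished at a point of the segment, then $V$ would be parallel to $Z$ and $\langle\Lambda V,V\rangle\leq0$, against Lemma~\ref{lem:Q}. So $\langle\rho,Z\rangle$ has the same sign at both endpoints, whereas $m'$ has opposite signs. By~\eqref{eq:detq}, $\det q<0$ at one of them, and Corollary~\ref{cor:germs}\,d) applies.

In case (3) we have $d<0$ by Lemma~\ref{lem:Q}, so there are two simple zeros. The four normals over a zero are related by $N\mapsto-N$ and by the isometry which rotates by $\pi$ about $E_3$, so they give the same value of $\det q$. The statement about the types follows from Corollary~\ref{cor:germs}\,d) and Lemma~\ref{lem:index}\,b). On the connected region $\{a>0,\ b>0,\ d<0\}$, the two values of $\det q$ are analytic semialgebraic functions of $(a,b)$. By~\eqref{eq:detq}, neither vanishes where~\eqref{eq:region} holds, and this includes a non-empty open subset of the region. So their zero sets have dimension at most one.
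\end{proof}

The spaces $\s^2(\kappa)\times\R$ are of type IV. Therefore Theorems~\ref{thm:uni} and~\ref{thm:nouni} show that every simply-connected homogeneous $3$-manifold is of one of the four types, and Theorem~\ref{thm:main} follows from Proposition~\ref{prop:table}.

\begin{remark}
The only spaces whose type is left undetermined are those of Theorem~\ref{thm:nouni}\,(3) in which $\det q$ vanishes at one zero of $F$ and is non-negative at the other. In them all indices lie in $[-2,2]$ and $u_g=g-1$ for $g\geq1$, but we do not know whether $u_0$ is $1$ or $2$.
\end{remark}

\end{document}
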